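\documentclass[11pt,reqno]{amsart}
\usepackage{amsfonts,amsmath,amsthm,amssymb}
\usepackage[paper=a4paper,margin=1in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bfa}{\mathbf{a}}
\newcommand{\bfb}{\mathbf{b}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ds}{\widetilde{d\sigma}}
\newcommand{\dist}{\operatorname{dist}}
\numberwithin{equation}{section}

\begin{document}
\title{A note on the chromatic numbers of rational and real space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the unit distance graphs on $\Q^n$ and $\R^n$ have the same chromatic number when $n\geq5$, a statement which is false for $n=2,3,4$. This number is already attained on $\Z^n$, with forbidden distance $\la^{1/2}$, whenever $\la$ is a multiple of a large factorial. We also show that for $n\geq3$ the density bounds for measurable colorings of $\R^n$ apply to all colorings. In particular $\chi(\Q^5)\geq17$ and $\chi(\Q^n)\geq(1.268+o(1))^n$.
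\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a subgroup of $\R^n$ and let $D\subset(0,\infty)$ be a nonempty set of distances. A pair of points whose distance lies in $D$ is an \emph{edge}, and a set with no edges is \emph{$D$-avoiding}. Define the chromatic number and the independence ratio by
\[
\chi(\Gamma,D)=\min\{k:\Gamma\text{ is a union of $k$ $D$-avoiding sets}\},\qquad
\alpha(\Gamma,D)=\inf_{G}\frac{\alpha(G)}{|G|}.
\]
Here $G$ runs over the finite nonempty subsets of $\Gamma$, and $\alpha(G)$ is the size of the largest $D$-avoiding subset of $G$. We put $\chi=\infty$ if no finite $k$ exists, and we omit $D$ when $D=\{1\}$. Clearly $\chi\geq1/\alpha$. By the de Bruijn--Erd\H os theorem \cite{dBE}, $\chi(\Gamma,D)$ is the supremum of the chromatic numbers of the finite subsets of $\Gamma$. Finding $\chi(\R^n)$ is the Hadwiger--Nelson problem; see \cite{Soifer} for its history.

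The trivial inequality $\chi(\Q^n)\leq\chi(\R^n)$ is strict in low dimensions. A regular simplex gives $\chi(\R^n)\geq n+1$, whereas $\chi(\Q^2)=2$ by Woodall \cite{Woodall}, and $\chi(\Q^3)=2$ and $\chi(\Q^4)=4$ by Benda and Perles \cite{BP}. The case $n\geq5$ was left open in \cite{BP}. Lower bounds for the two spaces have since been sought separately, with the rational ones lagging behind. Cibulka \cite{Cibulka} obtained $\chi(\Q^5)\geq8$, against $9$ for $\R^5$. In high dimensions one has
\[
\chi(\Q^n)\geq(1.199+o(1))^n,\qquad \chi(\R^n)\geq(1.239+o(1))^n
\]
by Ponomarenko and Raigorodskii \cite{PR} and by Raigorodskii \cite{Rai} respectively.

Better bounds are available when the color classes are measurable, a restriction studied by Falconer \cite{Falconer} and Sz\'ekely \cite{Szekely}. Let $m_n(D)$ be the supremum of the upper densities, along balls centered at the origin, of the Lebesgue measurable $D$-avoiding subsets of $\R^n$. Averaging over the translates of a finite set gives the inequality of Larman and Rogers \cite{LR},
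\begin{equation}\label{LR}
m_n(D)\leq\alpha(\R^n,D).
\end{equation}
Fourier analysis bounds the left side more effectively than any known finite graph does. Writing $m_n=m_n(\{1\})$, Bachoc, Passuello and Thiery \cite{BPT} prove $m_n\leq(1.268+o(1))^{-n}$. DeCorte, de Oliveira Filho and Vallentin \cite[Table 1]{DOV} prove
\begin{equation}\label{DOV}
m_3<\tfrac16,\quad m_4<\tfrac1{10},\quad m_5<\tfrac1{16},\quad m_6<\tfrac1{22},\quad m_7<\tfrac1{38},\quad m_8<\tfrac1{52}.
\end{equation}

This leaves two questions. Is rational space really easier to color than real space once $n\geq5$? And can a nonmeasurable coloring beat the density bounds? To our knowledge the first has not been decided for any $n\geq5$. We answer both in the negative, the second for $n\geq3$.

The tool for the first question comes from Cook's work \cite{Cook} on discrete spherical maximal functions. Cook showed that along the squared radii $2^l!$ the spherical maximal operator on $\Z^n$, $n\geq5$, is bounded on $\ell^p$ for every $p>1$, just as in the Euclidean lacunary theory. His proof builds on Bourgain \cite{Bou89} and on Magyar, Stein and Wainger \cite{MSW}. It compares the lattice sphere with the Euclidean sphere periodized modulo
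\[
Q_j=2^j!,
\]
uses the divisibility of the radius to remove the arithmetic characters, and telescopes in $j$. We use the same moduli, periodized multipliers and telescoping to show that lattice spheres with highly divisible radii constrain a coloring as much as Euclidean spheres do.

\begin{thm}\label{thm1}
Let $n\geq5$, let $D$ be a finite set of distances whose squares are integers, and let $\delta>0$. There is an $l$ such that every positive multiple $\la$ of $2^l!$ satisfies
\[
\chi(\Z^n,\la^{1/2}D)=\chi(\R^n,D),\qquad 0\leq\alpha(\Z^n,\la^{1/2}D)-\alpha(\R^n,D)\leq\delta .
\]
Consequently, for every set $D$ of distances with rational squares, finite or not,
\[
\chi(\Q^n,D)=\chi(\R^n,D),\qquad \alpha(\Q^n,D)=\alpha(\R^n,D).
\]
\end{thm}

The second question needs no number theory.

\begin{thm}\label{thm2}
Let $n\geq3$ and let $D\subset(0,\infty)$ be any nonempty set. Then $\alpha(\R^n,D)=m_n(D)$. Moreover, $\chi(\R^n,D)$ is the least number of measurable $D$-avoiding sets which cover almost all of $\R^n$.
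\end{thm}

Since $\chi\geq1/\alpha$, the two theorems and the density bounds quoted above give the following.

\begin{cor}\label{cor}
We have $\chi(\R^3)\geq7$ and $\chi(\R^4)\geq11$. For $n=5,6,7,8$ the number $\chi(\Q^n)=\chi(\R^n)$ is at least $17,23,39,53$ respectively, and in general it is at least $(1.268+o(1))^n$.
\end{cor}

For $\R^3,\dots,\R^8$ the best bounds we know of from explicit graphs are $6,9,9,12,16,19$; see \cite{Nech,EI}. Theorem \ref{thm1} does not determine the common value of the two chromatic numbers, but it transfers every lower bound for $\R^n$ to $\Q^n$. Its hypotheses cannot be dropped. It fails for $n=2,3,4$, as we have seen, and for odd $\la$ the parity of $x_1+\dots+x_n$ shows that $\chi(\Z^n,\{\la^{1/2}\})=2$.

Several other ingredients are borrowed. Dilating a lattice sphere by a highly divisible integer is the basis of Magyar's theorem on distances in dense subsets of $\Z^n$ \cite{Magyar,LM}, and Lemma \ref{circle}(i) is essentially his. Averages over a chain of such dilates appear in Slijep\v cevi\'c's work on the squares \cite{Sli}. Davies \cite{Davies} used Fourier analysis on a lattice to treat nonmeasurable colorings. Invariant random sets enter distance problems in \cite{FKW}, and the splitting of a representation into a continuous part and its complement is due to de Leeuw and Glicksberg \cite{dLG}. Finally, we recall, but have not been able to consult, a 2026 OpenAI preprint on five-colorings of the plane. As we remember it, it proves a planar unit distance analogue of Theorem \ref{thm2} by passing to the continuous part of an invariant random coloring. That strategy should be credited there. No result from that preprint is used below, and our principal claim is Theorem \ref{thm1}.

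\section{Outline}

Both proofs begin by making a coloring translation invariant. Give $\Gamma$ the discrete topology. A \emph{$\Gamma$-system} is a probability space $(X,\mu)$ with a measure preserving action of $\Gamma$, and $U^y$ denotes the unitary operator on $L^2(X)$ induced by $y\in\Gamma$. Call $f:X\to[0,1]$ \emph{$D$-free} if
\[
\langle U^yf,f\rangle=0\quad\text{for all }y\in\Gamma\text{ with }|y|\in D.
\]

\begin{lemma}\label{corr}
\textup{(i)} If $\chi(\Gamma,D)\leq k$, then some $\Gamma$-system carries $D$-free functions $f_1,\dots,f_k$ with $f_1+\dots+f_k=1$.

\textup{(ii)} Some $\Gamma$-system carries a $D$-free function $f$ with $\int f\geq\alpha(\Gamma,D)$.
\end{lemma}

\begin{proof}
For (i), let $X\subset\{1,\dots,k\}^\Gamma$ be the set of colorings with $D$-avoiding classes. It is nonempty, compact and shift invariant. As $\Gamma$ is abelian, $X$ carries an invariant Radon probability measure. Let $f_i$ indicate that the origin has color $i$.

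For (ii), let $X\subset\{0,1\}^\Gamma$ be the compact space of $D$-avoiding subsets of $\Gamma$, and let $f$ indicate that the origin belongs to the set. Each finite nonempty $F\subset\Gamma$ contains a $D$-avoiding set $A_F$ with $|A_F|\geq\alpha(\Gamma,D)|F|$. The measure $|F|^{-1}\sum_{y\in F}\delta_{A_F-y}$ gives the continuous function $f$ an integral of at least $\alpha(\Gamma,D)$. Any weak-$*$ limit point of these measures along a F\o lner net is invariant.
\end{proof}

We now introduce the multipliers for Theorem \ref{thm1}. Write $e(z)=e^{2\pi iz}$, let $\sigma$ be the rotation invariant probability measure on the unit sphere, and put
\[
\ds(\theta)=\int e(w\cdot\theta)\,d\sigma(w),\qquad
\widehat{\omega_\la}(\xi)=\frac1{r(\la)}\sum_{x\in\Z^n,\ |x|^2=\la}e(x\cdot\xi),
\]
where $r(\la)$ is the number of terms in the sum. Fix an even Schwartz function $\phi\geq0$ with integral one whose Fourier transform $\widetilde\phi(\theta)=\int\phi(u)e(u\cdot\theta)\,du$ vanishes for $|\theta|\geq1$. Thus $\widetilde\phi$ is real, $|\widetilde\phi|\leq1$ and $\widetilde\phi(0)=1$.

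Let $D$ be as in the first part of Theorem \ref{thm1}. Given a parameter $\Lambda\geq1$, set $N=\la^{1/2}/\Lambda$, and call $j$ \emph{admissible} if $Q_j^2$ divides $\la$ and $N\geq2Q_j$. For admissible $j$ and $t\in D$ define
\begin{align*}
W_{j,t}(\xi)&=\widehat{\omega_{t^2\la/Q_j^2}}(Q_j\xi),\\
V_{j,t}(\xi)&=\sum_{\bfb\in Q_j^{-1}\Z^n}\widetilde\phi\big(N(\xi-\bfb)\big)^2\,\ds\big(t\la^{1/2}(\xi-\bfb)\big).
\end{align*}
The first is the average of $e(x\cdot\xi)$ over those points of the sphere $|x|=t\la^{1/2}$ which lie in $Q_j\Z^n$. The second is the periodized Euclidean multiplier of \cite[Section 3]{Cook}, with a narrower cutoff. For each $\xi$ at most one of its terms is nonzero.

The estimate we need is the following. For every $\eps>0$ there are $\Lambda$, $j_0$, $J$ and $l$ such that, for all positive multiples $\la$ of $Q_l$, the indices $j_0\leq j<j_0+J$ are admissible and
\begin{equation}\label{main}
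\sup_{\xi}\ \frac1J\sum_{j=j_0}^{j_0+J-1}\big|W_{j,t}(\xi)-V_{j,t}(\xi)\big|\leq\eps\qquad\text{for all }t\in D.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm1}, assuming \eqref{main}]
Since $\la^{-1/2}\Z^n\subset\R^n$, we have
\[
\chi(\Z^n,\la^{1/2}D)\leq\chi(\R^n,D),\qquad \alpha(\Z^n,\la^{1/2}D)\geq\alpha(\R^n,D).
\]
Also $\chi(\R^n,D)\leq\chi(\R^n)^{|D|}<\infty$. Choose finite sets $G,G'\subset\R^n$ such that $G$ has chromatic number $\chi(\R^n,D)$ and $\alpha(G')/|G'|\leq\alpha(\R^n,D)+\delta/2$. Let $E\geq1$ bound the number of edges of each. Apply \eqref{main} with $\eps=\min(1,\delta)/(2E)$, and let $\la$ be a positive multiple of $Q_l$.

On any $\Z^n$-system define, for each real point $y\in\R^n$,
\[
S_{j,y}f=\Big(\frac{Q_j}{N}\Big)^n\sum_{x\in Q_j\Z^n}\phi\Big(\frac{x-\la^{1/2}y}{N}\Big)\,U^xf.
\]
By Poisson summation the multiplier of $S_{j,y}$ is
\begin{equation}\label{poisson}
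s_{j,y}(\xi)=\sum_{\bfb\in Q_j^{-1}\Z^n}\widetilde\phi\big(N(\xi-\bfb)\big)\,e\big(\la^{1/2}y\cdot(\xi-\bfb)\big).
\end{equation}
In particular $s_{j,y}(0)=1$, so $S_{j,y}$ is a convex combination of the operators $U^x$. The terms of \eqref{poisson} have disjoint supports. Hence, if $|u-v|=t\in D$ and $dR$ is the Haar probability measure on $O(n)$,
\begin{equation}\label{rot}
\int_{O(n)}s_{j,Ru}(\xi)\,\overline{s_{j,Rv}(\xi)}\,dR=V_{j,t}(\xi).
\end{equation}

Let $f$ be $\la^{1/2}D$-free. Let $\nu$ be its spectral measure on the torus, so that $\langle U^xf,f\rangle=\int e(x\cdot\xi)\,d\nu(\xi)$. The mass of $\nu$ is $\|f\|_2^2\leq\int f$, and freeness gives $\int W_{j,t}\,d\nu=0$. Choose $j\in[j_0,j_0+J)$, $R\in O(n)$ and $z\in X$ independently at random, and put
\[
p_f(v)=(S_{j,Rv}f)(z)\in[0,1],\qquad v\in\R^n.
\]
Then $\mathbb E\,p_f(v)=\int f$. For every edge $\{u,v\}$ of length $t$, \eqref{rot} and \eqref{main} give
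\begin{equation}\label{edge}
\mathbb E\,p_f(u)p_f(v)=\frac1J\sum_j\int\big(V_{j,t}-W_{j,t}\big)\,d\nu\leq\eps\int f.
\end{equation}

Let $k=\chi(\Z^n,\la^{1/2}D)$ and take $f_1,\dots,f_k$ from Lemma \ref{corr}(i). Then $\sum_ip_{f_i}(v)=1$. Given $(j,R,z)$, color the points of $G$ independently, giving $v$ the color $i$ with probability $p_{f_i}(v)$. By \eqref{edge} the expected number of monochromatic edges is at most $E\eps<1$. So $G$ is $k$-colorable, and $k\geq\chi(\R^n,D)$.

Next take $f$ from Lemma \ref{corr}(ii). Given $(j,R,z)$, retain the points $v\in G'$ independently with probabilities $p_f(v)$, and then delete one end of each retained edge. What remains is $D$-avoiding, so
\[
\alpha(G')\geq|G'|\int f-E\eps\geq|G'|\,\alpha(\Z^n,\la^{1/2}D)-\delta/2 .
\]
This proves the first part of the theorem.

Now let $D$ be any set of distances with rational squares. The edges of a given finite subset of $\R^n$ have their lengths in a finite nonempty set $D'\subset D$. For some positive integer $a$ the elements of $aD'$ have integer squares. Apply the first part to $aD'$ with $\la=Q_l^2$. It shows that the subgroup $(aQ_l)^{-1}\Z^n$ of $\Q^n$, with distance set $D'$, has chromatic number $\chi(\R^n,D')$ and independence ratio at most $\alpha(\R^n,D')+\delta$. The finite subset and $\delta$ were arbitrary, so the second part follows.
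\end{proof}

For Theorem \ref{thm2} we work in an $\R^n$-system, where the action need not be continuous in any sense. Let $H$ be the real Hilbert space $L^2(X)$, and let $P$ be the orthogonal projection onto the closed invariant subspace
\[
H_0=\{h\in H:\|U^yh-h\|\to0\text{ as }|y|\to0\}.
\]
The statement which takes the place of \eqref{main} is that, for $n\geq3$,
\begin{equation}\label{main2}
\text{if $f$ is $D$-free, then so is $Pf$.}
\end{equation}

Section 3 proves \eqref{main}. Section 4 proves \eqref{main2} and deduces Theorem \ref{thm2}. The last section treats colorings with many forbidden distances.

\section{Lattice estimates}

The arithmetic input is the approximation formula of Magyar, Stein and Wainger \cite[Section 3 and Proposition 4.1]{MSW}. Put $I_\la(\xi)=\la^{1-n/2}r(\la)\widehat{\omega_\la}(\xi)$. For $n\geq5$ and all integers $\la\geq1$ one has, uniformly in $\xi$,
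\begin{equation}\label{MSW}
I_\la(\xi)=c_n\sum_{q=1}^\infty\sum_{\substack{a\bmod q\\(a,q)=1}}e\Big(-\frac{\la a}q\Big)\sum_{\bfa\in\Z^n}F_q(a,\bfa)\,\zeta(q\xi-\bfa)\,\ds\Big(\la^{1/2}\Big(\xi-\frac{\bfa}q\Big)\Big)+O(\la^{1-n/4}).
\end{equation}
Here $c_n>0$ is a constant, and $\zeta$ is a fixed smooth function supported in $(-1/2,1/2)^n$ and equal to one near the origin. The normalized Gauss sums
\[
F_q(a,\bfa)=q^{-n}\sum_{s\in(\Z/q\Z)^n}e\big((a|s|^2+s\cdot\bfa)/q\big)
\]
are $O(q^{-n/2})$. We also use the classical bounds $I_\la(0)\geq c>0$ for $n\geq5$ and $\ds(\theta)=O(|\theta|^{-(n-1)/2})$. All these constants depend only on $n$.

\begin{lemma}\label{circle}
Let $n\geq5$ and $\eta>0$. There are an integer $q_1\geq1$ and a constant $C\geq1$ with the following property. For every $B\geq1$ there is a $\la_0$ such that, for all integers $\la\geq\la_0$,
\begin{enumerate}
\item[(i)] $|\widehat{\omega_\la}(\xi)|\leq\eta$ whenever $\dist\big(\xi,(q_1!)^{-1}\Z^n\big)\geq C\la^{-1/2}$;
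\item[(ii)] $|\widehat{\omega_\la}(\la^{-1/2}\theta)-\ds(\theta)|\leq\eta$ whenever $|\theta|\leq B$.
\end{enumerate}
\end{lemma}

\begin{proof}
For given $\xi$ and $q$ at most one $\bfa$ contributes to \eqref{MSW}, so the $q$th term is $O(q^{1-n/2})$. This is summable because $n\geq5$. Let $I^*_\la$ be the part of the series with $q\leq q_1$. We can fix $q_1$ so that $|I_\la-I_\la^*|\leq c\eta/2$ everywhere, for all large $\la$. Recall that $\widehat{\omega_\la}(\xi)=I_\la(\xi)/I_\la(0)$.

Under the hypothesis of (i), every $\bfa/q$ with $q\leq q_1$ is at distance at least $C\la^{-1/2}$ from $\xi$. So $I_\la^*(\xi)=O(C^{-(n-1)/2})$, which is at most $c\eta/2$ in absolute value once $C$ is large. This gives (i).

For (ii), let $\xi=\la^{-1/2}\theta$ with $|\theta|\leq B$. If $\la$ is large in terms of $B$ and $q_1$, then for each $q\leq q_1$ only $\bfa=0$ contributes, and $\zeta(q\xi)=1$. Therefore $I^*_\la(\xi)=I^*_\la(0)\,\ds(\theta)$. It follows that $|I_\la(\xi)-I_\la(0)\ds(\theta)|\leq c\eta$, and we divide by $I_\la(0)$.
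\end{proof}

For a single $j$ the multipliers $W_{j,t}$ and $V_{j,t}$ need not be close, because Gauss sums survive at fractions whose denominators do not divide $Q_j$. However, the fractions that matter have denominators dividing $Q_{j+1}$. A given frequency can therefore cause trouble for only one value of $j$. To make this precise, define the major arcs
\[
\mathfrak M_j=\{\xi:\dist(\xi,Q_j^{-1}\Z^n)<\Lambda\la^{-1/2}\},
\]
which increase with $j$.

\begin{lemma}\label{ladder}
For every $\eta>0$ there are $\Lambda$, $j_0$ and $\la_0$ such that
\[
|W_{j,t}-V_{j,t}|\leq2\eta+2\big(1_{\mathfrak M_{j+1}}-1_{\mathfrak M_j}\big)
\]
whenever $t\in D$, $j\geq j_0$ is admissible, and $\la/Q_j^2\geq\la_0$.
\end{lemma}

\begin{proof}
Take $q_1$ and $C$ from Lemma \ref{circle}, and choose $j_0$ with $2^{j_0}\geq q_1$. The quotient $Q_{j+1}/Q_j$ is a product of $2^j$ consecutive integers, so it is divisible by $Q_j$. Thus
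\begin{equation}\label{div}
Q_j^2\mid Q_{j+1},\qquad\text{and}\qquad q_1!\,Q_j\mid Q_{j+1}\quad\text{for }j\geq j_0.
\end{equation}
Since $\ds$ tends to zero at infinity and $\widetilde\phi$ is continuous with $\widetilde\phi(0)=1$, we can choose $\Lambda\geq C$ such that
\begin{equation}\label{cut}
\big|1-\widetilde\phi(\theta/\Lambda)^2\big|\,|\ds(t\theta)|\leq\eta\qquad\text{for all }\theta\in\R^n,\ t\in D.
\end{equation}
Take $\la_0$ from Lemma \ref{circle} with $B=\Lambda\max D$. Put $\la'=t^2\la/Q_j^2$. This is an integer, and $\la'\geq\la_0$ because $t\geq1$. There are three cases.

Suppose first that $\xi\in\mathfrak M_j$. Write $\xi=\bfb+\la^{-1/2}\theta$ with $\bfb\in Q_j^{-1}\Z^n$ and $|\theta|<\Lambda$. As $Q_j\bfb\in\Z^n$,
\[
W_{j,t}(\xi)=\widehat{\omega_{\la'}}\big((\la')^{-1/2}t\theta\big),\qquad V_{j,t}(\xi)=\widetilde\phi(\theta/\Lambda)^2\,\ds(t\theta).
\]
By Lemma \ref{circle}(ii) and \eqref{cut}, both are within $\eta$ of $\ds(t\theta)$.

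Suppose next that $\xi\notin\mathfrak M_{j+1}$. Then $V_{j,t}(\xi)=0$. By \eqref{div},
\[
\dist\big(Q_j\xi,(q_1!)^{-1}\Z^n\big)\geq Q_j\dist\big(\xi,Q_{j+1}^{-1}\Z^n\big)\geq\Lambda Q_j\la^{-1/2}\geq C(\la')^{-1/2}.
\]
Lemma \ref{circle}(i) now gives $|W_{j,t}(\xi)|\leq\eta$.

Finally, on $\mathfrak M_{j+1}\setminus\mathfrak M_j$ we use only that both multipliers are bounded by one.
\end{proof}

To obtain \eqref{main}, apply Lemma \ref{ladder} with $\eta=\eps/4$ and take $J\geq4/\eps$. Choose $l\geq j_0+J$ so large that
\[
Q_l\geq\max(\la_0,4\Lambda^2)\,Q_{j_0+J}^2 .
\]
If $\la$ is a positive multiple of $Q_l$, then by \eqref{div} every $j$ with $j_0\leq j<j_0+J$ is admissible, and $\la/Q_j^2\geq\la_0$. On summing Lemma \ref{ladder} over these $j$ the indicator functions telescope. The left side of \eqref{main} is therefore at most $2\eta+2/J\leq\eps$. This completes the proof of Theorem \ref{thm1}.

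\section{Euclidean estimates}

Fix an $\R^n$-system with $n\geq3$. For $v\neq0$ let $P_v$ be the orthogonal projection onto
\[
H_v=\{h\in H:\|U^{sv}h-h\|\to0\text{ as }s\to0\}.
\]
This subspace is closed and invariant, so $P_v$ commutes with every $U^y$, as does $P$. Any bounded operator which commutes with all the $U^y$ maps $H_v$ into itself. Applying this to the self-adjoint operator $P_{v'}$ shows that $P_v$ and $P_{v'}$ commute. By the triangle inequality, $H_{v_1}\cap\dots\cap H_{v_n}=H_0$ for every basis $v_1,\dots,v_n$ of $\R^n$.

\begin{lemma}\label{planes}
If $h\perp H_0$ and $\eps>0$, then the set $\mathcal B=\{v\neq0:\|P_vh\|>\eps\}$ is contained in finitely many hyperplanes through the origin.
\end{lemma}

\begin{proof}
Let $v_1,\dots,v_k\in\mathcal B$ be such that any $n$ or fewer of them are linearly independent. For $I\subset\{1,\dots,k\}$ put
\[
E_I=\prod_{i\in I}P_{v_i}\prod_{i\notin I}(1-P_{v_i}).
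\]
These are mutually orthogonal projections with sum $1$. If $|I|\geq n$, then the range of $E_I$ lies in $H_0$, so $E_Ih=0$. Hence
\[
k\eps^2\leq\sum_i\|P_{v_i}h\|^2=\sum_I|I|\,\|E_Ih\|^2\leq(n-1)\|h\|^2.
\]
We may therefore take such a family with $k$ maximal. Every element of $\mathcal B$ then lies in the span of at most $n-1$ of its members.
\end{proof}

The next lemma is where $n\geq3$ is used. A sphere then contains circles of every small radius, and the chords of these circles depend linearly on the radius.

\begin{lemma}\label{chords}
Let $h\perp H_0$, $w\neq0$ and $\eps>0$. There are points $w_1,\dots,w_k$ with $|w_i|=|w|$ and $|w_i-w|<\eps$ such that
\[
\Big\|\frac1k\sum_{i=1}^kU^{w_i}h\Big\|\leq2\eps .
\]
\end{lemma}

\begin{proof}
Fix a positive integer $k\geq\|h\|^2/\eps^2$, and cover $\mathcal B$ by one or more hyperplanes as in Lemma \ref{planes}. Choose $z$ with $|z|=|w|$ and $|z-w|<\eps/2$ such that $z^\perp$ is none of these hyperplanes. Since $\dim z^\perp\geq2$, the unit sphere of $z^\perp$ is not covered by finitely many proper affine subspaces of $z^\perp$. So we can successively choose unit vectors $v_1,\dots,v_k\in z^\perp$ such that no difference $v_i-v_j$ with $i\neq j$ lies in any of the hyperplanes. Put
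\[
w_i(s)=sv_i+\big(1-s^2/|z|^2\big)^{1/2}z,\qquad 0\leq s<\delta,
\]
with $\delta$ so small that these points are defined and within $\eps$ of $w$. They all have length $|w|$, and $w_i(s)-w_j(s)=s(v_i-v_j)$.

Identify $[0,\delta)$ with the discrete abelian group $\R/\delta\Z$, and let $\mathfrak m$ be a translation invariant mean on its bounded functions. An interval of length $\tau<\delta$ has $\lfloor\delta/\tau\rfloor$ disjoint translates, so its mean is at most $2\tau/\delta$. For $v\neq0$ define $h_v\in H$ by
\[
\langle h_v,g\rangle=\mathfrak m_s\langle U^{sv}h,g\rangle\qquad\text{for all }g\in H.
\]
Let $0<\tau<\delta$. The number $s+\tau$ agrees with its reduction modulo $\delta$ unless $s\geq\delta-\tau$. The invariance of $\mathfrak m$ therefore gives $\|U^{\tau v}h_v-h_v\|\leq4\tau\|h\|/\delta$. Thus $h_v\in H_v$, and
\[
\big|\mathfrak m_s\langle U^{sv}h,h\rangle\big|=|\langle h_v,P_vh\rangle|=\big|\mathfrak m_s\langle U^{sv}P_vh,P_vh\rangle\big|\leq\|P_vh\|^2.
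\]
For $v=v_i-v_j$ with $i\neq j$ the right side is at most $\eps^2$. Expanding the square, we find
\[
\mathfrak m_s\Big\|\frac1k\sum_iU^{w_i(s)}h\Big\|^2\leq\frac{\|h\|^2}k+\eps^2\leq2\eps^2 .
\]
So some value of $s$ gives the required points.
\end{proof}

\begin{lemma}\label{free}
We have $P1=1$. If $f$ is $D$-free, then $Pf$ is $D$-free and $\int Pf=\int f$.
\end{lemma}

\begin{proof}
The constants lie in $H_0$, so $P1=1$ and $\int Pf=\langle f,P1\rangle=\int f$. The space $H_0$ is closed under taking positive parts. As $f\geq0$, the positive part of $Pf$ is at least as close to $f$ as $Pf$ is. Uniqueness of the nearest point in $H_0$ gives $Pf\geq0$. The same argument for $1-f$ gives $Pf\leq1$.

Write $f=Pf+h$ and let $|w|\in D$. For every $y$ with $|y|=|w|$,
\[
0=\langle U^yf,f\rangle=\langle U^yPf,Pf\rangle+\langle U^yh,h\rangle .
\]
Average this over the points $y=w_i$ of Lemma \ref{chords} and let $\eps\to0$. The last term tends to zero. The other tends to $\langle U^wPf,Pf\rangle$, because $Pf\in H_0$.
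\end{proof}

This establishes \eqref{main2}, and it remains to produce measurable sets.

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $g\in H_0$ be $D$-free. The map $y\mapsto U^yg$ is uniformly continuous from $\R^n$ to $H$. For each $k\geq1$, let $y_k$ denote the rounding of $y$ to a grid so fine that $\|U^{y_k}g-U^yg\|\leq2^{-k}$ for all $y$. Then
\[
\Phi(y,z)=\limsup_{k\to\infty}\,(U^{y_k}g)(z)
\]
is jointly measurable on $\R^n\times X$ and takes values in $[0,1]$. For every $y$ we have $\Phi(y,\cdot)=U^yg$ almost everywhere.

Put $A_z=\{y:\Phi(y,z)>0\}$. By freeness and Fubini's theorem, for almost every $z$ the set $A_z\cap(A_z-w)$ is null for all $w$ in a fixed countable dense subset of $\{w:|w|\in D\}$. Translation is continuous in $L^1_{\rm loc}$, so the same then holds for every $w$ with $|w|\in D$. For such $z$, the set $A_z^*$ of Lebesgue density points of $A_z$ is $D$-avoiding. Indeed, if $y$ and $y+w$ were both density points, then $A_z\cap(A_z-w)$ would have positive measure. The sets $A_z^*$ and $A_z$ differ by a null set.

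Suppose that $\chi(\R^n,D)\leq k$. Apply this construction to $Pf_1,\dots,Pf_k$, with the $f_i$ from Lemma \ref{corr}(i). These functions are $D$-free and sum to one by Lemma \ref{free}. So for almost every $z$ the resulting $k$ measurable $D$-avoiding sets cover almost all of $\R^n$. Conversely, suppose $k$ such sets are given. Every finite subset of $\R^n$ has a translate inside their union, and is therefore $k$-colorable. Hence $\chi(\R^n,D)\leq k$.

Finally, apply the construction to $Pf$, with $f$ from Lemma \ref{corr}(ii). Since $\Phi(\cdot,z)\leq1_{A_z}$, the expected density of $A_z^*$ in any ball is at least $\int Pf\geq\alpha(\R^n,D)$. By Fatou's lemma for bounded functions, applied along balls of integer radius, $A_z^*$ has upper density at least $\alpha(\R^n,D)$ for a set of $z$ of positive measure. Thus $m_n(D)\geq\alpha(\R^n,D)$, and \eqref{LR} is the reverse inequality.
\end{proof}

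\section{Further remarks}

Because the set $D$ was allowed to be general, results on measurable sets with many excluded distances also become results on arbitrary colorings. We use two of them, both valid for $n\geq2$. First, a measurable subset of $\R^n$ of positive upper density realizes every sufficiently large distance \cite{FKW,Bou86}. Second, Bukh \cite{Bukh} proved that
\[
\lim_{t\to\infty}m_n(D_1\cup tD_2)=m_n(D_1)\,m_n(D_2)
\]
for finite sets $D_1$ and $D_2$.

\begin{thm}\label{thm3}
Let $n\geq3$. If $D$ is unbounded, then $\chi(\R^n,D)=\infty$. For every $k\geq1$ there is a set $D$ of $k$ positive integers with
\[
\chi(\R^n,D)\geq\tfrac12\,m_n^{-k}\geq\tfrac12(n+1)^k .
\]
For $n\geq5$ both statements hold with $\Q^n$ in place of $\R^n$, provided that the distances have rational squares.
\end{thm}

\begin{proof}
If $D$ is unbounded, the first quoted result gives $m_n(D)=0$. Using the second repeatedly, with $D_2=\{1\}$ and $t$ a large integer, we obtain a set $D$ of $k$ integers with $m_n(D)\leq2m_n^k$. Also $m_n\leq1/(n+1)$, by \eqref{LR} applied to a simplex. Theorem \ref{thm2} gives $\chi(\R^n,D)\geq1/m_n(D)$, and Theorem \ref{thm1} gives the rational statements.
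\end{proof}

Since $\chi(\R^n,D)\leq\chi(\R^n)^{|D|}$, the largest chromatic number obtainable with $k$ distances grows exponentially in $k$ in every fixed dimension $n\geq3$. Erd\H os \cite{Erdos} asked whether this growth is polynomial in the plane. Our argument does not reach that case.

Two points remain open here. We have not shown that the exceptional null set in Theorem \ref{thm2} can be removed, so the measurable chromatic number in the strict sense could still exceed $\chi(\R^n)$. Also, the modulus in Theorem \ref{thm1} is effective in terms of the number of edges of a critical graph, but it is surely far larger than necessary. It would be interesting to know which primes must divide $\la$, and to what powers, before $\chi(\Z^n,\{\la^{1/2}\})$ reaches $\chi(\R^n)$.

\end{document}
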